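\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\St}{\mathrm{St}}
\newcommand{\s}{\wedge}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
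\newtheorem*{namedtheorem}{Theorem}

\title{The telescope conjecture at height 2 and the cyclotomic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burklund, Hahn, Levy and Schlank disproved the telescope conjecture by showing that, for $n \ge 2$, the infinite cyclotomic extension of the $T(n)$-local sphere is not faithful. We show that at height $2$, and at every prime, this is the only way in which the conjecture fails: the extension is $K(2)$-local, so $K(2)$-localization coincides with cyclotomic completion. This settles the height $2$ case of a question of Barthel, Carmeli, Schlank and Yanovski. The proof establishes a horizontal vanishing line in the resolutions based on Ravenel's approximations to $BP$, of a height which does not depend on the approximation. As applications, we identify the fiber of the map from a height $2$ telescope to its $E(2)$-localization, and we prove the height $2$ telescope conjecture for $\Sigma^\infty K(\ZZ,3)$. We also show that $v_2$-periodic classes in the $N$-stem of a type $2$ complex have Adams-Novikov filtration at most $N^{1/2+o(1)}$, which is the growth rate conjectured by Hopkins and Smith.
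\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{The telescope conjecture}

Let $p$ be a prime and let $Y$ be a finite $p$-local spectrum of type $n \geq 1$. Inverting a $v_n$-self map \cite{HS} produces the telescope $\widehat{Y}$, whose homotopy groups record the $v_n$-periodic families in $\pi_*Y$. Any such telescope is denoted $T(n)$. The map
$$ \widehat{Y} \to Y_{E(n)} \simeq Y_{K(n)} $$
compares these families with groups that can be approached through the cohomology of the Morava stabilizer group. Ravenel \cite{Rav84} conjectured that no information is lost.

\begin{namedtheorem}[Telescope Conjecture]
The map $\widehat{Y} \to Y_{E(n)}$ is an equivalence. Equivalently, every $T(n)$-local spectrum is $K(n)$-local.
\end{namedtheorem}

\subsection*{The approach through resolutions}

At height $1$ the conjecture is a theorem of Mahowald \cite{Mah} and Miller \cite{Mil}. A key step of Mahowald's proof is a vanishing line in the $\mathrm{bo}$-resolution.

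Beaudry, Behrens, Bhattacharya, Culver and Xu \cite{BBBCX} pursued the same program at height $2$ and $p = 2$, using the $\mathrm{tmf}$-resolution of the Bhattacharya-Egger complex $Z$. They proved that the Adams-Novikov spectral sequence for $Z_{E(2)}$ collapses, but their vanishing line was too steep to control $\widehat{Z}$. Following Mahowald, Ravenel and Shick \cite{MRS}, they made a conjecture about the map
$$ \pi_*\widehat{Z} \to \pi_*Z_{E(2)}. $$
Its kernel should consist of families lying along parabolas, and its cokernel should be accounted for by the class $\zeta_2$, which comes from the determinant on the Morava stabilizer group.

\subsection*{The disproof of the telescope conjecture}

The determinant did turn out to be central. Carmeli, Schlank and Yanovski \cite{CSY} lifted the Galois extensions of $S_{K(n)}$ which it classifies to a tower of \emph{cyclotomic extensions}
$$ S_{T(n)} \to S_{T(n)}[\omega_p] \to S_{T(n)}[\omega_{p^2}] \to \cdots \to S_{T(n)}[\omega_{p^\infty}]. $$
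Localization of $T(n)$-local spectra with respect to the last term is called \emph{cyclotomic completion} \cite[Sec.~7.3]{BCSY}. There are inclusions
$$ \{K(n)\text{-local}\} \subseteq \{\text{cyclotomically complete}\} \subseteq \{T(n)\text{-local}\}. $$
Using algebraic $K$-theory and the cyclotomic redshift theorem of \cite{BMCSY}, Burklund, Hahn, Levy and Schlank \cite{BHLS} proved that the second inclusion is strict for every $n \ge 2$.

This leaves the question of whether anything else goes wrong, that is, whether the first inclusion is an equality. The possibility that $S_{T(n)}[\omega_{p^\infty}]$ is $K(n)$-local is raised in the introduction of \cite{CSY}. The question is posed in \cite[Question~7.36]{BCSY}, and is recorded as open in \cite[Sec.~1.1]{BHLS} and \cite[Sec.~1]{Rav26}.

\subsection*{Main results}

\emph{We prove that at height $2$ the telescope conjecture becomes true after cyclotomic completion.} The prime is arbitrary. Write
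$$ \Omega_m := S_{T(2)}[\omega_{p^m}], \qquad \Omega := S_{T(2)}[\omega_{p^\infty}]. $$

\begin{namedtheorem}[Cyclotomic telescope theorem (Theorem~\ref{thm:main})]
For every spectrum $Y$, the $T(2)$-localization of $\Omega \s Y$ is $K(2)$-local. The spectra $T(2) \s \Omega$ and $K(2)$ have the same Bousfield class, and a $T(2)$-local spectrum is $K(2)$-local if and only if it is cyclotomically complete.
\end{namedtheorem}

This has several concrete consequences. The height $2$ telescope conjecture holds for $\Sigma^\infty K(\ZZ,3)$ (Corollary~\ref{cor:KZ3}). The fiber of $S_{T(2)} \to S_{K(2)}$ is a sequential colimit of explicit invertible spectra, so the classes of $\pi_*\widehat{Z}$ which die in $Z_{E(2)}$ are exactly those divisible by an Euler class of the cyclotomic tower (Corollary~\ref{cor:fiber}). Over the cyclotomic $\ZZ_2$-extension, the homotopy of $\widehat{Z}$ becomes free of rank $8$ over $\FF_2[v_2^{\pm 1}]$ (Corollary~\ref{cor:Z}).

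Like Mahowald's proof, ours rests on a vanishing line. In place of $\mathrm{bo}$ or $\mathrm{tmf}$ we use the whole sequence of Ravenel spectra $X_l$, usually written $T(l)$, which satisfy $BP_*X_l = BP_*[t_1, \ldots, t_l]$.

\begin{namedtheorem}[Vanishing line theorem (Theorem~\ref{thm:line})]
Fix a telescope $T(2)$. There is a constant $c$ such that, for every $m \geq 2$ and every spectrum $Y$, each class of $X_{2m-2}$-Adams filtration at least $c$ in $\pi_*(T(2) \s \Omega_m \s Y)$ is zero.
\end{namedtheorem}

The essential point is that $c$ does not depend on $m$. After inverting $v_2$, the $E_2$-term of the $X_l$-resolution is governed by the cohomology of a finite $p$-group of rank $4$. In the $K(2)$-local setting, its four polynomial generators are killed by four exterior classes. Three of those classes exist before any localization; they correspond to the three exterior generators which survive in the height $2$ calculations of \cite{MRS}. We show that adjoining $\omega_{p^m}$ cuts the group down to one of rank $3$, on which these three differentials suffice.

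The vanishing line also gives information about finite complexes themselves. Hopkins and Smith conjectured that the largest Adams-Novikov filtration occurring in the first $N$ stable stems is $N^{1/2+o(1)}$; see \cite[Sec.~2]{Bur}. The nilpotence theorem gives the bound $o(N)$. We prove the conjectured upper bound for $v_2$-periodic classes.

\begin{namedtheorem}[Parabola theorem (Theorem~\ref{thm:parabola})]
Let $Y$ be a finite spectrum of type $2$ and let $\epsilon > 0$. There is a constant $C$ such that, for $N \ge 1$, every $v_2$-periodic class in $\pi_N Y$ has Adams-Novikov filtration at most $CN^{1/2+\epsilon}$.
\end{namedtheorem}

\subsection*{Future directions}

We do not compute $\pi_*\widehat{Z}$, and we do not decide the parabola conjecture of \cite{BBBCX}. Our results reduce the comparison of $\widehat{Z}$ with $Z_{E(2)}$ to the study of a single sequence of Euler classes. These seem to be the natural candidates for the generators $x_i$ of that conjecture.

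The method is special to low heights. The calculations of \cite{MRS} suggest that at height $n$ only $\binom{n+1}{2}$ of the $n^2$ exterior classes exist before localization, while the determinant removes just one direction.

\subsection*{Conventions}

\begin{itemize}
\item Spectra are $p$-local. Ring spectra are unital and associative up to homotopy.
\item $H_*$ is mod $p$ homology, $\FF = \br{\FF}_p$, and $I_2 = (p,v_1)$.
\item $Y^s$ is the $s$-fold smash power of $Y$.
\item ANSS = Adams-Novikov spectral sequence.
\end{itemize}

\subsection*{Organization of the paper}

Section~\ref{sec:background} collects the facts we use about Adams filtrations, Ravenel's spectra, the Morava stabilizer group and the cyclotomic extensions.

In Section~\ref{sec:classes} we construct the homotopy classes on which the argument depends. They are lifts of $v_{l+1}$ and $v_{l+2}$, the three exterior classes, and a class which detects the determinant.

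In Section~\ref{sec:convergence} we use the classical Adams spectral sequence to show that the $X_l$-resolution of a height $2$ telescope converges.

Section~\ref{sec:line} contains the proof of the vanishing line theorem. In Section~\ref{sec:telescope} we deduce the cyclotomic telescope theorem and its corollaries, and in Section~\ref{sec:parabola} we prove the parabola theorem.

\section{Background}\label{sec:background}

\subsection{Adams filtrations}

For a ring spectrum $E$, let $J_E \to S$ be the fiber of the unit. A class in $\pi_*Y$ has \emph{$E$-filtration at least $s$} if it comes from $\pi_*(J_E^s \s Y)$. The following is a variant of the exponent of nilpotence of \cite{Mat}.

\begin{defn}
Let $\exp_E(M)$ be the least $c \le \infty$ such that, for every spectrum $Y$, all classes of $E$-filtration at least $c$ in $\pi_*(M \s Y)$ are zero.
\end{defn}

It is enough to test finite spectra $Y$.

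\begin{lem}\label{lem:exp}
\
\begin{enumerate}
\item The number $\exp_E(M)$ does not increase when $M$ is replaced by a retract or by $M \s Y$. It is subadditive in cofiber sequences, and $\exp_E(E \s M) \le 1$.
\item If there is a unital map $E \to E'$, then $\exp_E(M) \le \exp_{E'}(M)$.
\item We have $\exp_E(M) \le \exp_{E'}(M) \cdot \exp_E(E' \s M)$. In particular,
$$\exp_{E \s E'}(M) \le \exp_E(M) \cdot \exp_{E'}(M).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $M_1 \to M_2 \to M_3$ be a cofiber sequence, with exponents $c_i$. The image in $\pi_*(J_E^{c_1} \s M_2 \s Y)$ of a class in $\pi_*(J_E^{c_1+c_3} \s M_2 \s Y)$ dies in $J_E^{c_1} \s M_3 \s Y$. It therefore comes from $J_E^{c_1} \s M_1 \s Y$, and so dies in $M_2 \s Y$. The rest of (1) and (2) is immediate.

For (3), put $c = \exp_{E'}(M)$. Then $\pi_*(M \s Y)$ injects into $\pi_*(S/J_{E'}^c \s M \s Y)$, and $S/J_{E'}^c$ is built from the $c$ spectra $E' \s J_{E'}^i$ with $i < c$. Now apply (1). The last inequality follows by applying the first one twice.
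\end{proof}

\subsection{Ravenel's spectra}\label{sec:X}

By \cite[Sec.~6.5]{Rav86} there are homotopy commutative ring spectra $X_l$, with ring maps $X_l \to BP$ and unital maps $X_l \to X_{l+1}$, such that
$$ BP_*X_l = BP_*[t_1, \ldots, t_l] \subset BP_*BP. $$
When $l$ is understood we write
$$ X := X_l, \qquad J := J_{X}, \qquad \br{X} := \Sigma J, \qquad n := \abs{t_{l+1}} = 2p^{l+1}-2. $$
The cofiber $BP/X$ has one cell of dimension $n$, and its other cells have dimension at least $n+2$. Let
$$ \rho : X_*Y \to BP_*Y $$
be the natural map. By connectivity, the Hopf algebroid
$$ (A, W) := (\ZZ_{(p)}[v_1, \ldots, v_l], \: A[t_1, \ldots, t_l]) $$
maps to $(X_*, X_*X)$, and $X \s X$ is free over $X$ on the monomials in the $t_i$. Thus $X_*Y$ is a $W$-comodule, and the $E_2$-term of the $X$-based Adams spectral sequence is $\Ext_W(A, X_*Y)$.

\begin{lem}\label{lem:BPtoX}
A class of $BP$-filtration at least $s$ has $X_l$-filtration at least $s$ for all $l \gg 0$.
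\end{lem}

\begin{proof}
The class comes from $D \s Y$ for a finite subcomplex $D$ of $J_{BP}^s$. The inclusion of $D$ lifts to $J_{X_l}^s$ for $l \gg 0$.
\end{proof}

\begin{lem}\label{lem:nil}
Let $E$ be a ring spectrum. Any finite subset of the kernel of $\rho: X_*E \to BP_*E$ generates a nilpotent two-sided ideal.
\end{lem}

\begin{proof}
The map $BP_*(X \s E) \to BP_*(BP \s E)$ is injective, so the subset defines a $BP$-null map from a finite wedge of spheres to $X \s E$. This map is smash nilpotent by \cite[Thm.~1]{DHS}.
\end{proof}

\subsection{A type 2 ring spectrum}

Let $F_0$ be the Smith-Toda complex $V(1)$ if $p$ is odd, and the complex $Z$ if $p = 2$. In both cases $H^*F_0$ is free over $E[Q_0,Q_1]$, and $BP_*F_0$ is free over $BP_*/I_2$ on even generators (for $Z$, see \cite[(3.2)]{BE}). Define ring spectra
$$ F := F_0 \s DF_0, \qquad T := \widehat{F}. $$
By evenness, the $MU$-module $MU \s F_0$ is a wedge of suspensions of $MU/p \s_{MU} MU/v_1$, on which $p$ and $v_1$ act as zero. Hence $p = v_1 = 0$ in the ring $BP_*F$. By connectivity we may \emph{fix an integer $k \ge 3$} such that $p = v_1 = 0$ in $(X_l)_*F$ for every $l \ge k$.

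A suitable $v_2$-self map $v \in \pi_*F$ agrees with a power $v_2^q \in X_*$ in every Morava $K$-theory of $X \s F$. Their difference is nilpotent by \cite[Thm.~3]{HS}, so $v_2$ is invertible in $X_*T$.

Finally, let $M(p)$ be the Moore spectrum and put
$$ R := X_k \s F, \qquad V := X_k/v_1 \s M(p). $$
The spectrum $V$ is connective, $\pi_0V = \FF_p$, $\pi_1V = 0$, and
$$ BP_*V = BP_*/I_2[s_1, \ldots, s_k], $$
where $s_i$ denotes the class $t_i \in BP_*X_k$. The map $X_k \to R$ extends over $X_k/v_1$, and the unit of $R$ extends over $M(p)$. Multiplying the two extensions gives a map $V \to R$ under $X_k$. We will not need a multiplication on $V$.

\subsection{The Morava stabilizer group}

Let $\mc{H}$ be the Honda formal group law of height $2$ over $\FF$. It is classified by $v_2 \mapsto 1$ and $v_i \mapsto 0$ for $i \ne 2$. Its group $S_2$ of strict automorphisms consists of the elements
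$$ g = 1 + t_1(g)\Pi + t_2(g)\Pi^2 + \cdots, \qquad t_i(g) \in \FF_{p^2}, $$
where $\Pi^2 = p$ and coefficients are lifted by the Teichm\"uller map. Let $\det$ be the reduced norm, and define
$$ U_l := \{ g \: : \: t_1(g) = \cdots = t_l(g) = 0 \}, \qquad G := S_2/U_l. $$

Modulo $I_2$, the element $\eta_R(v_{i+2})$ involves only $t_1, \ldots, t_i$, and \cite[Sec.~4.3]{Rav86}
\begin{equation}\label{eq:etaR}
\eta_R(v_{i+2}) \equiv v_{i+2} + v_2t_i^{p^2} - v_2^{p^i}t_i \mod (I_2, t_1, \ldots, t_{i-1}).
\end{equation}
We therefore have a Hopf algebroid
$$ (\mc{A}, \mc{W}) := (\FF_p[v_2^{\pm 1}, v_3, \ldots, v_{l+2}], \: \mc{A}[t_1, \ldots, t_l]). $$
A $\mc{W}$-comodule is the same as a $W$-comodule with a compatible $\mc{A}$-module structure, and its cobar complexes over $W$ and $\mc{W}$ agree. We write $M^\flat := \FF \otimes_{\mc{A}} M$ for the fiber at $\mc{H}$, and use the same notation for modules over $A$ or $BP_*$. The next lemma is a finite version of Morava's change of rings theorem.

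\begin{lem}\label{lem:flat}
\
\begin{enumerate}
\item The functor $M \mapsto M^\flat$ from $\mc{W}$-comodules to $G$-modules is exact, and $\Ext^s_W(A,M) = 0$ if and only if $H^s(G; M^\flat) = 0$.
\item The same holds for $l = \infty$ and discrete $S_2$-modules, and extension of scalars to $l = \infty$ corresponds to inflation. If a $\mc{W}$-comodule $M$ embeds in a $v_2^{-1}BP_*BP/I_2$-comodule $M'$, then $M^\flat$ embeds in $(M')^\flat$.
\item The $G$-module $O := W^\flat = \FF[t_1, \ldots, t_l]$ is free.
\end{enumerate}
\end{lem}

\begin{proof}
Setting $v_2 = 1$ and extending scalars to $\FF$ is exact and faithful on graded comodules, so we may do this first. By (\ref{eq:etaR}) and for degree reasons, the image of $\eta_R(v_{i+2})$ in $O$ is monic of degree $p^2$ in $t_i$. Hence $\eta_R$ makes $O$ faithfully flat over $\FF[v_3, \ldots, v_{l+2}]$, and the extension is a $G$-torsor. This gives (3). It also shows that $(-)^\flat$ is an equivalence of categories \cite{Hov}, which gives (1) and the first sentence of (2). The kernel of $M^\flat \to (M')^\flat$ corresponds to a subcomodule of $M$ which maps to zero in $M'$, so it vanishes.
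\end{proof}

\subsection{The cyclotomic extensions}\label{sec:cyc}

Put $B_m := B\ZZ/p^m$ and $K_m := K(\ZZ/p^m,2)$. By \cite{CSY}, reduction modulo $p^{m-1}$ is the first projection in a splitting of commutative ring spectra
\begin{equation}\label{eq:split}
(\Sigma^\infty_+ K_m)_{T(2)} \simeq (\Sigma^\infty_+K_{m-1})_{T(2)} \times \Omega_m.
\end{equation}
The factor $\Omega_m$ is a faithful $(\ZZ/p^m)^\times$-Galois extension of $S_{T(2)}$. The inclusions $\ZZ/p^m \subset \ZZ/p^{m+1}$ induce maps $\Omega_m \to \Omega_{m+1}$, whose $T(2)$-local colimit is $\Omega$.

If $K(2)_*Y$ is even, put
$$ \mc{K}(Y) := \pi_*(BP \s Y)_{K(2)}/I_2, $$
with a disjoint base point added when $Y$ is a space. This is a comodule over $v_2^{-1}BP_*BP/I_2$, and $\mc{K}(Y)^\flat = \FF \otimes_{K(2)_*} K(2)_*Y$ (see \cite[Sec.~8]{HSt}). Since $BP \s T \s Y$ is $K(2)$-local, there is a natural multiplicative map of comodules
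$$ \mc{K}(Y) \to BP_*(T \s Y). $$

We use the following results of Ravenel and Wilson \cite{RW}, in the form proved at all primes in \cite[Sec.~2]{HL}. The module $\mc{K}(B_m)$ embeds in $\mc{K}(\CC P^\infty)$, with basis the classes $\beta_i$ dual to $x^i$ for $i < p^{2m}$. The cup product $B_m \s B_m \to K_m$ gives classes $\beta_i \circ \beta_j$ which generate the algebra $\mc{K}(K_m)$. The ring $\mc{K}(K_m)^\flat$ is the ring of functions on the group of alternating pairings
$$ e(x,x') : \mc{H}[p^m] \times \mc{H}[p^m] \to \GG_{\mathrm{mult}}, $$
and $\beta_i \circ \beta_j$ takes the coefficient of $x^i(x')^j$. This group is cyclic of order $p^m$, and
$$ e(gx,gx') = e(x,x')^{\det g}. $$
For $m = 1$ we have $\beta_1 \circ \beta_1 = 0$, and a nontrivial pairing satisfies
\begin{equation}\label{eq:e1}
e(x,x') \equiv 1 + ax(x')^p \mod x^2, \qquad a \ne 0.
\end{equation}
By (\ref{eq:split}), $\mc{K}(\Omega_m)^\flat$ is the ring of functions on the pairings of order exactly $p^m$.

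\section{Computations in $X$-homology}\label{sec:classes}

In this section we lift certain algebraic classes to $X$-homology. We assume throughout that $l \ge k+4$.

\subsection{The Adams-Novikov spectral sequence in a range}

Let $Y$ be $V$ or $X \s V$. By change of rings \cite[Sec.~7.1]{Rav86}, the $E_2$-term of the ANSS for $X \s Y$ is
$$ E^s := \Ext^s_{\Sigma}(BP_*/I_2, BP_*Y), \qquad \Sigma := BP_*BP/(I_2, t_1, \ldots, t_l). $$

\begin{lem}\label{lem:range}
In stems at most $2p^{l+2}$, the odd part of $X_*Y$ is $E^1$, and $\rho$ maps the even part onto $E^0$. On the even part, $\rho$ is injective below the stem $2p^{l+2}-2p-2$.
\end{lem}

\begin{proof}
Filter the cobar complex by powers of $(v_2, v_3, \ldots)$, then by the degree of the coefficients, and then by the May filtration. This bounds $E^*$ by the tensor product of a nonnegatively graded vector space with the algebra on the classes $h_{i,j} = [t_i^{p^j}]$ for $i > l$. For $p = 2$ this algebra is polynomial. For $p$ odd it is exterior, and there are also the polynomial generators $b_{i,j}$.

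The first class with $s = 2$ lies in the stem $pn-2 = 2p^{l+2}-2p-2$. The first class with $s \ge 3$ lies in the stem $(p+1)n-3 > 2p^{l+2}$. Since internal degrees are even, the lemma follows.
\end{proof}

\subsection{The classes $z_i$}

\begin{lem}\label{lem:z}
For $1 \le i \le l$ there are classes $z_i \in X_*F$ with $\rho(z_i) = v_{i+2}$, whose coactions satisfy
$$ \psi(z_i) \equiv 1 \otimes z_i - t_i^{p^2} \otimes v_2 + t_i \otimes v_2^{p^i} \mod (t_1, \ldots, t_{i-1}). $$
\end{lem}

\begin{proof}
For $i \le l-2$, take $v_{i+2} \in X_*$ and use (\ref{eq:etaR}).

For $i \in \{l-1, l\}$, the class $v_{i+2} \in BP_*V$ is $\Sigma$-primitive, so it lifts to $X_*V$ by Lemma~\ref{lem:range}. In the coaction of the lift, the coefficient of a nonconstant monomial not involving $t_1$ has degree at most $2p^{l+2}-2p^2$. That coefficient is determined by its image under $\rho$, so the congruence holds in $X_*V$.

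Now map to $X_*R$, which is free over $X_*F$ on the monomials in $s_1, \ldots, s_k$, and let $z_i$ be the constant coefficient. The $s_j$ are primitive modulo $(t_1, \ldots, t_k)$, so the congruence is preserved.
\end{proof}

\subsection{Three differentials}

Put
$$ \tau_1 := t_{l+1}, \qquad \tau_2 := t_{l+1}^p, \qquad \tau_3 := t_{l+2}. $$
An $\FF$-point of $BP_*V$ with $v_2 \ne 0$ consists of a $p$-typical formal group law $\mc{F}$ of height $2$ and a truncated isomorphism $\sigma(x) = \sum^{\mc{F}}_{i \le k} s_ix^{p^i}$ with target $\mc{F}$. Define $U_l(\mc{F})$ as for $\mc{H}$. The $\tau_a$ are linearly independent homomorphisms $U_l(\mc{F}) \to \FF$ which vanish on $U_{l+2}(\mc{F})$. Put $\phi_a^\sigma(g) := \tau_a(\sigma^{-1}g\sigma)$. Comparing the coefficients of $x^{p^{l+1}}$ and $x^{p^{l+2}}$ gives
\begin{equation}\label{eq:phi}
\phi^\sigma_1 = t_{l+1}, \qquad \phi^\sigma_2 = t_{l+1}^p, \qquad \phi^\sigma_3 = t_{l+2} - s_1t_{l+1}^p + s_1^{p^{l+1}}t_{l+1}.
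\end{equation}

In internal degrees at most $\abs{t_{l+2}}$, the two units of $\Sigma$ agree, the $\Sigma$-comodules $BP_*V$ and $BP_*(X \s V)$ are trivial, and $t_{l+1}$ and $t_{l+2}$ are primitive. The last point uses $v_1 = 0$. Hence in these degrees $E^1$ consists of the sums $\sum c_a\tau_a$ with $c_a \in BP_*Y$. By Lemma~\ref{lem:range}, the formulas (\ref{eq:phi}) define classes
$$ h_1, h_2, h_3 \in X_*V. $$

\begin{lem}\label{lem:prim}
The classes $h_a$ are primitive.
\end{lem}

\begin{proof}
A point $(\mc{F}, \theta, \sigma)$ of $BP_*(X \s V)$ with $v_2 \neq 0$ has stabilizer $U_l(\mc{F})$, so a class in $\Ext^1_{BP_*BP}(BP_*, BP_*(X \s V))$ restricts at that point to a homomorphism $U_l(\mc{F}) \to \FF$. The restriction of $h_a$ is $\phi_a^\sigma$. This holds by construction when $\theta$ is the identity, and every point is isomorphic to one of that kind.

The restriction does not depend on $\theta$. Hence the two images of $h_a$ in $\pi_*(X \s X \s V)$ have the same restriction at every point with $v_2 \ne 0$. By Lemma~\ref{lem:range}, their difference is a sum $\sum c_b\tau_b$ with $c_b$ in the polynomial ring $BP_*(X \s V)$. The $\tau_b$ are independent, so each $c_b$ vanishes wherever $v_2 \ne 0$, and is therefore zero.
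\end{proof}

We next record the $d_2$-differentials on the $h_a$ in the $X$-resolution. Let $\br{O} := O/\FF$. The stabilizer of a point $(\mc{H}, \sigma)$ is $U_k$. Evaluating the $BP$-Hurewicz image of a class $\eta \in \pi_*(J^2 \s V)$ at this point gives an invariant in $(\br{O} \otimes \br{O})^{U_k}$. The connecting maps of the sequences
$$ 0 \to \br{O} \to O \otimes \br{O} \to \br{O} \otimes \br{O} \to 0, \qquad 0 \to \FF \to O \to \br{O} \to 0 $$
carry this invariant to a class $[\eta]_\sigma \in H^2(U_k/U_l; \FF)$.

\begin{prop}\label{prop:eta}
There are classes $\eta_a \in \pi_{d_a}(J^2 \s V)$, for $a = 1,2,3$, which map to zero in $\pi_*V$ and have the following property. For every $\sigma$, the class $[\eta_a]_\sigma$ is, up to sign, the pushforward along $\phi_a^\sigma$ of the class of the extension
$$ 1 \to U_l/U_{l+2} \to U_k/U_{l+2} \to U_k/U_l \to 1. $$
\end{prop}

\begin{proof}
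Let $\bar{h}_a \in \pi_*(\br{X} \s V)$ be the image of $h_a$. It maps to zero in $\pi_*\Sigma V$. By Lemma~\ref{lem:prim} its $X$-Hurewicz image vanishes, so it is the boundary of a class in $\pi_*(\br{X}^2 \s V)$. Desuspending twice gives $\eta_a$.

The two cofiber sequences involved are short exact in $BP$-homology. By the geometric boundary theorem \cite[Thm.~2.3.4]{Rav86}, the first connecting map sends the Hurewicz image of $\eta_a$ to the class of $\bar{h}_a$ in $\Ext^1$.

Now evaluate at $(\mc{H},\sigma)$. The class $h_a$ gives a cocycle $h: U_k \to O$, whose restriction to $U_l$ is $\phi^\sigma_a \cdot 1$. After changing $h$ by a coboundary, which does not affect this restriction, its reduction $U_k \to \br{O}$ is inflated from a cocycle on $U_k/U_l$ representing the image of $\eta_a$ under the first connecting map. Let $g \mapsto \tilde{g}$ be a section of $U_k \to U_k/U_l$. Then $[\eta_a]_\sigma$ is represented by the coboundary of $g \mapsto h(\tilde{g})$, which is
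$$ (g,g') \mapsto h(\tilde{g}\tilde{g}') - h(\widetilde{gg'}) = \phi_a^\sigma\big((\widetilde{gg'})^{-1}\tilde{g}\tilde{g}'\big). \qedhere $$
\end{proof}

\subsection{Detecting the determinant}

In this subsection $l = 2m-2$. The class $\beta_{p^{l+1}}$ lies just outside the range in which $X$-homology and $BP$-homology agree. Its circle product with $\beta_{p^l}$ lifts nevertheless.

\begin{prop}\label{prop:w}
For $m \gg 0$, there is a class $w \in X_*(R \s T \s \Omega_m)$ such that $\rho(w)$ is the image of $\beta_{p^l} \circ \beta_{p^{l+1}} \in \mc{K}(\Omega_m)$.
\end{prop}

\begin{proof}
We use reduced homology. By the Gysin sequence, the even part of $BP_*(V \s B_m)$ injects into $BP_*(V \s \CC P^\infty)$, and it contains $\beta_i$ for $0 < i < p^{2m}$. The same holds with $R \s T$ in place of $V$, so these classes are compatible with the $\beta_i$ in $\mc{K}(B_m)$. By connectivity, $\beta_{p^l}$ lifts uniquely to a class $u \in X_*(V \s B_m)$.

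Let $\iota : B_1 \to B_m$ and $\pi : B_m \to B_1$ be induced by inclusion and reduction. Let $\varepsilon \in \pi_2(V \s B_1) \cong \FF_p$ be the class with Hurewicz image $\beta_1$. Then $\iota_*\varepsilon$ generates $\pi_2(V \s B_m)$.

The bottom cell $t: S^n \to BP/X$ induces a surjection
$$ \pi_2(V \s B_m) \to \pi_{n+2}(BP/X \s V \s B_m). $$
Since $\beta_{p^{l+1}}$ has degree $n+2$, the obstruction to lifting it to $X$-homology is a multiple of $t \s \iota_*\varepsilon$. Form circle products using the map $V \s V \to R \s R \to R$ and compatible pairings of $X$ with $X$, $BP$ and $BP/X$. The obstruction to lifting $u \circ \beta_{p^{l+1}}$ is then a multiple of the image of $u \circ \iota_*\varepsilon$. It suffices to show that
$$ u \circ \iota_*\varepsilon = 0 \quad \text{in } X_*(R \s T \s K_m). $$

Bilinearity of the cup product gives $u \circ \iota_*\varepsilon = \iota_*(\pi_*u \circ \varepsilon)$, where $\iota$ also denotes $K_1 \to K_m$. Modulo $I_2$, the series $[p^{m-1}](x)$ begins with $v_2^qx^{p^l}$, where $q = (p^l-1)/(p^2-1)$. Hence $\pi_*u = v_2^q\varepsilon$, and we are reduced to the class
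$$ \varepsilon \circ \varepsilon \in \pi_4(R \s T \s K_1). $$
This class does not depend on $m$, and its $BP$-Hurewicz image is $\beta_1 \circ \beta_1 = 0$. By Lemma~\ref{lem:BPtoX}, its $X$-Hurewicz image vanishes for $m \gg 0$.
\end{proof}

\begin{lem}\label{lem:separate}
Let $e$ be a pairing of order $p^m$, and let $c$ be prime to $p$. Then $\beta_{p^l} \circ \beta_{p^{l+1}}$ takes different values on $e$ and $e^{1+cp^{m-1}}$.
\end{lem}

\begin{proof}
We have $[p^{m-1}]_{\mc{H}}(x) = x^{p^l}$, so $e(x,x')^{p^{m-1}} = e_1(x^{p^l}, (x')^{p^l})$ for a nontrivial alternating pairing $e_1$ on $\mc{H}[p]$. Since $e(0,x') = 1$, equation (\ref{eq:e1}) gives
$$ e^{1+cp^{m-1}} \equiv e + ca\,x^{p^l}(x')^{p^{l+1}} \mod x^{p^l+1}. \qedhere $$
\end{proof}

\section{Convergence of the $X$-resolution}\label{sec:convergence}

Here we prove that $\exp_X(T)$ is finite for each $l$ (Proposition~\ref{prop:converge}), with no control over its growth. By Lemma~\ref{lem:exp}(2) we may assume $l \ge k+4$. In this section $E_r(-)$ denotes the classical Adams spectral sequence.

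\subsection{Weights}

A class in the $N$-stem and Adams filtration $s$ has \emph{weight} $N - s\abs{v_2}$. Thus $v_2$ has weight $0$, and $d_r$ lowers weight by $1 + r\abs{v_2}$. A map of bigraded groups is \emph{eventually bijective} if, in each fixed weight, it is bijective for $s \gg 0$. For a finite spectrum $Y$, put
$$ M_r(Y) := E_r(X \s F \s Y). $$

\begin{lem}\label{lem:weights}
The weights of $M_2(Y)$ are bounded below. For each $r$, the map $M_r(Y) \to v_2^{-1}M_r(Y)$ is eventually bijective.
\end{lem}

\begin{proof}
We use the vanishing line theorem of \cite{AD, MW}. Give $Q_i$ the slope $\abs{Q_i}$, and $P^s_t$ the slope $p\abs{P^s_t}/2$. If a bounded below module has no Margolis homology for the operations of slope less than $d$, then its groups $\Ext^{s,t}$ vanish for $t < ds - c$, for some constant $c$.

The cohomology of $X \s F \s Y$ has no Margolis homology for $Q_0$ and $Q_1$, because of the factor $F$. It has none for the even degree operations $P^s_t$ with $t \le l$, because of the factor $X$. Taking $d = \abs{Q_2}$ gives the first claim. For $X/v_2 \s F \s Y$ the $Q_2$-homology vanishes as well, so multiplication by $v_2$ on $M_2(Y)$ is eventually bijective. The second claim follows by induction on $r$.
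\end{proof}

Let $\Gamma$ be the group scheme $\Spec H_*X = \Spec \FF_p[t_1, \ldots, t_l]$. Let $\Gamma_i$ be the normal subgroup defined by $t_1 = \cdots = t_{i-1} = 0$, so that $\Gamma_i/\Gamma_{i+1} = \GG_a$. Since $X \s X$ is free over $X$, the $M_r(Y)$ form a spectral sequence of $\Gamma$-modules.

Let $\mc{Z}$ be the algebra of permanent cycles in $M_2(S)$, with the invariant central class $v_2$ inverted. The classes $z_i$ of Lemma~\ref{lem:z} have positive Adams filtration, because $H_*(X \s F)$ injects into $H_*(BP \s F)$. No differential hits filtration $1$, so they give classes $\bar{z}_i \in \mc{Z}$ with
\begin{equation}\label{eq:zbar}
\psi(\bar{z}_i) \equiv 1 \otimes \bar{z}_i \pm t_i^{p^2} \otimes v_2 \mod (t_1, \ldots, t_{i-1}).
\end{equation}

\subsection{Steinberg complexes}

We use a version of J.~Smith's construction \cite[App.~C]{Rav92}. Let $\St$ be the second Steinberg module of $GL_d$, with highest weight $(p^2-1)(d-1, \ldots, 1, 0)$. It is injective over the second Frobenius kernel of $GL_d$ \cite[II.10.2]{Jan}. It is also a tilting module whose highest weight has distinct parts, so it is split off from a tensor power of the standard representation by an idempotent in the group algebra of the symmetric group \cite[Ch.~II.E]{Jan}. This idempotent lifts to $\ZZ_{(p)}$, since $\QQ$ is a splitting field.

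For $1 \le i \le l$, take $d = p^i$ and apply the idempotent to a smash power of $\CC P^{p^i}$. We obtain a nonzero finite spectrum $\St_i$ with even cells. The action of $\Gamma$ on $\widetilde{H}_*\CC P^{p^i}$ embeds $\Gamma/\Gamma_{i+1}$ in $GL_d$. Therefore $\Gamma_{i+1}$ acts trivially on $H_*\St_i$, and $H_*\St_i$ is injective over every subgroup of the second Frobenius kernel of $\Gamma/\Gamma_{i+1}$. Put
$$ K := \St_1 \s \cdots \s \St_l. $$
Each $X \s \CC P^{p^i}$ is free over $X$, so
$$ E_r(X \s K \s F \s Y) \cong H_*K \otimes M_r(Y) $$
as spectral sequences of $\Gamma$-modules.

\begin{lem}\label{lem:steinberg}
For every $\Gamma$-equivariant $\mc{Z}$-module $M$, we have $H^a(\Gamma; H_*K \otimes M) = 0$ for $a > 0$.
\end{lem}

\begin{proof}
Put $M^{(l+1)} = M$ and $M^{(i)} = (H_*\St_i \otimes M^{(i+1)})^{\Gamma_i/\Gamma_{i+1}}$. By the Hochschild-Serre spectral sequence, it suffices to show that $M' = H_*\St_i \otimes M^{(i+1)}$ has no higher cohomology over $\Gamma_i/\Gamma_{i+1} = \GG_a$.

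The module $M'$ is injective over the second Frobenius kernel $\alpha_{p^2} \subset \GG_a$. By (\ref{eq:zbar}), the class $z = \pm \bar{z}_i/v_2$ is $\Gamma_{i+1}$-invariant, so it acts on $M'$. Moreover $\FF_p[z]$ is equivariantly isomorphic to the coordinate ring of $\GG_a/\alpha_{p^2}$. Hence the $\alpha_{p^2}$-invariants of $M'$ form a Hopf module for $\GG_a/\alpha_{p^2}$, and are cofree.
\end{proof}

\begin{lem}\label{lem:pages}
The weights of $E_2(K \s F \s Y)$ are bounded below. For each $r$, the map
$$ E_r(K \s F \s Y) \to (H_*K \otimes M_r(Y))^\Gamma $$
is eventually bijective.
\end{lem}

\begin{proof}
Consider the Cartan-Eilenberg spectral sequence
$$ H^a(\Gamma; H_*K \otimes M_2(Y)) \Rightarrow E_2(K \s F \s Y). $$
The coefficients are injective over the second Frobenius kernel of $\Gamma$, because $H_*\St_l$ is. So the cohomology can be computed from a reduced cobar complex for $\FF_p[t_1^{p^2}, \ldots, t_l^{p^2}]$. Since $p^2\abs{t_1} \ge \abs{v_2}+2$, the weights of $H^a$ are at least $a - c$ for a constant $c$.

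This gives the first claim, and shows that only finitely many $a$ contribute to each weight. By Lemmas~\ref{lem:weights} and \ref{lem:steinberg}, the contribution of each $a > 0$ to a fixed weight vanishes in high filtration. This proves the case $r = 2$.

The cycles and boundaries in $v_2^{-1}M_r(Y)$ are equivariant $\mc{Z}$-modules. By Lemma~\ref{lem:steinberg}, the functor $(H_*K \otimes -)^\Gamma$ is exact on such modules. The general case follows by induction on $r$, using Lemma~\ref{lem:weights}.
\end{proof}

\subsection{Finiteness of the exponent}

\begin{prop}\label{prop:converge}
For every $l$ we have $\exp_{X_l}(T) < \infty$.
\end{prop}

\begin{proof}
Consider the finite ring spectrum $F' := K \s F \s DK$. We first construct a $v_2$-self map of weight $0$, as in \cite{HS}. Choose $r$ so large that no $d_{r'}$ with $r' \ge r$ can be nonzero on a class of weight $0$ in $E_{r'}(F')$. By Lemma~\ref{lem:pages}, a large power $v_2^q$ lifts to $E_r(F')$. The lift is a permanent cycle, and detects some $v \in \pi_*F'$. In $X_*F'$ the difference $v - v_2^q$ has negative weight, so it is nilpotent. Thus $v$ is a $v_2$-self map, and $v^{-1}F' \simeq K \s DK \s T$.

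Let $Y$ be finite. Suppose that $\alpha \in \pi_*(F' \s Y)$ is not $v$-power torsion, but maps to zero in $X_*(F' \s Y)$. The weights of the classes $v^i\alpha$ do not increase and are bounded below. Replacing $\alpha$ by such a multiple, we may assume that they are constant. If $x$ detects $\alpha$, then $v^ix$ detects $v^i\alpha$ for every $i$. The image of $x$ in $E_r(X \s F' \s Y)$ vanishes for some $r$, and then so do the images of all the $v^ix$. This contradicts Lemma~\ref{lem:pages}.

We conclude that $\exp_X(K \s DK \s T) \le 1$. By Lemma~\ref{lem:exp}(1), the finite spectra $D$ with $\exp_X(D \s T) < \infty$ form a thick subcategory. It contains the type $0$ spectrum $K \s DK$, so it contains $S$ by the thick subcategory theorem \cite[Thm.~7]{HS}.
\end{proof}

\section{The vanishing line}\label{sec:line}

In this section $m$ is large, $l = 2m-2$, and $E$ denotes the ring spectrum
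$$ E := R^3 \s T \s \Omega_m. $$
We will prove that $\exp_X(E) \le 7$.

\subsection{Overview of the strategy}

Using the map $V \to R$, regard
$$ \xi_a := (\eta_a, 1) $$
as an element of $\pi_{d_a}((J^2 \vee \Sigma^{d_a}X) \s R)$. Multiplication by $\xi_a$ gives a cofiber sequence
$$ \Sigma^{d_a}R \xrightarrow{\xi_a} (J^2 \vee \Sigma^{d_a}X) \s R \to N_a. $$
The second wedge summand is there to make the first map injective in $X$-homology. Since $\eta_a$ maps to zero in $\pi_*R$, the map $J^2 \s R \to R$, extended by zero on the second summand, factors through $N_a$. With $N := N_1 \s N_2 \s N_3$, we obtain a factorization
\begin{equation}\label{eq:factor}
J^6 \s R^3 \to N \to R^3.
\end{equation}

The heart of the argument is the following statement.

\begin{prop}\label{prop:acyclic}
For every spectrum $Y$ and every $s > 0$,
$$ \Ext^s_W(A, X_*(N \s T \s \Omega_m \s Y)) = 0. $$
\end{prop}

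We do not know the ring $X_*E$. However, the nilpotence theorem will let us filter away the kernel of $\rho$. What remains is a question about representations of the finite group $G$. There the $N_a$ become Carlson's modules for the classes $[\eta_a]_\sigma$, and the question can be answered with support varieties.

\subsection{Reduction to a commutative ring}

Let $P_a := \Sigma^{-2}(W/A)^{\otimes 2} \oplus \Sigma^{d_a}W$. This comodule is free over $A$, and
$$ X_*((J^2 \vee \Sigma^{d_a}X) \s Y) \cong P_a \otimes_A X_*Y $$
for every $Y$. Using the $a$th copy of $R$, we regard $\xi_a$ as a primitive element of $P_a \otimes_A X_*E$. For $a \ne b$, the coefficients of $\xi_a$ commute with those of $\xi_b$, because they come from different smash factors.

Let $\mc{C}_0 \subset BP_*E$ be the image of the commutative ring
$$ \mc{K}(X_k^3 \s \Omega_m) = \mc{K}(\Omega_m)[s_i^{(a)} \: : \: 1 \le i \le k, \: 1 \le a \le 3]. $$
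The comodule algebra $\rho^{-1}(\mc{C}_0) \subset X_*E$ contains $v_2^{-1}$, the classes $z_i$, the classes $s_i^{(a)}$, the class $w$ of Proposition~\ref{prop:w}, and the coefficients of the $\xi_a$. These finitely many elements lie in a finitely generated subcomodule of $\rho^{-1}(\mc{C}_0)$. Let $\mc{B}$ be the $A$-algebra which that subcomodule generates, and put
$$ \mc{C} := \rho(\mc{B}), \qquad \mathfrak{n} := \ker(\mc{B} \to \mc{C}). $$
Then $\mc{C}$ is a commutative $\mc{W}$-comodule algebra, finitely generated over $\FF_p$. It is therefore finitely presented as an associative algebra, and so $\mathfrak{n}$ is a finitely generated ideal. By Lemma~\ref{lem:nil}, the invariant ideal $\mathfrak{n}$ is nilpotent.

For a $W$-comodule $M$ with a compatible $\mc{B}$-module structure, let $\Phi(M)$ be the quotient of $P_1 \otimes P_2 \otimes P_3 \otimes M$ by the images of the three maps given by multiplication by the $\xi_a$. Each $\xi_a$ has coefficient $1$ on the basis element $1 \in W$. Write $P_a = A \oplus P_a'$ accordingly. Since the coefficients of different $\xi_a$ commute, there is a natural isomorphism of $A$-modules
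$$ \Phi(M) \cong P_1' \otimes P_2' \otimes P_3' \otimes M. $$
In particular $\Phi$ is exact. Applying the three cofiber sequences in turn gives
$$ X_*(N \s T \s \Omega_m \s Y) \cong \Phi(X_*(E \s Y)). $$

Filter $X_*(E \s Y)$ by the powers of $\mathfrak{n}$. This filtration is finite, and its quotients are $\mc{C}$-modules. If $M$ is a $\mc{C}$-module, then
$$ \Phi(M)^\flat \cong L_1 \otimes_{\mc{C}^\flat} L_2 \otimes_{\mc{C}^\flat} L_3 \otimes_{\mc{C}^\flat} M^\flat, \qquad L_a := (P_a^\flat \otimes_\FF \mc{C}^\flat)/\mc{C}^\flat\xi_a. $$
By Lemma~\ref{lem:flat}(1), Proposition~\ref{prop:acyclic} will follow once we show that this $G$-module has no higher cohomology.

We can make the $L_a$ finite. By Lemma~\ref{lem:flat}(3), the module $P_a^\flat = (\br{O} \otimes \br{O}) \oplus O$ is the sum of the second cosyzygy of $\FF$ and a free $\FF[G]$-module. The element $\xi_a$ involves only finitely many of the free summands. The others contribute summands to $\Phi(M)^\flat$ which are free over $\FF[G]$, so we discard them. Each $L_a$ is then free of finite rank over $\mc{C}^\flat$.

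\begin{lem}\label{lem:fibers}
Let a finite $p$-group $G$ act on a finitely generated commutative $\FF$-algebra $C$. Let $L$ be an equivariant $C$-module which is free of finite rank. Suppose that, for each maximal ideal $x$, the fiber $L(x)$ is projective over the stabilizer $G_x$. Then $H^s(G; L \otimes_C M) = 0$ for all $s > 0$ and all equivariant $C$-modules $M$.
\end{lem}

\begin{proof}
A simple equivariant module of finite length is induced from the residue field at some $x$. For such $M$ the cohomology is $H^s(G_x; L(x)) = 0$. So the claim holds for all $M$ of finite length.

In general we may assume that $M$ is finitely generated. The cohomology group is then a finitely generated module over the noetherian ring $C^G$. Its completion at a maximal ideal $\mathfrak{m}$ is $\varprojlim_i H^s(G; L \otimes_C M/\mathfrak{m}^iM) = 0$.
\end{proof}

\subsection{The support of the three classes}

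Let $x$ be a maximal ideal of $\mc{C}^\flat$. By Lemma~\ref{lem:flat}(2), $\mc{C}^\flat$ is a subring of $\mc{C}_0^\flat$. It contains the $s_i^{(a)}$, so the extension is finite. Hence $x$ is the image of a point
$$ (\sigma_1, \sigma_2, \sigma_3, e), $$
where the $\sigma_a$ are truncated isomorphisms and $e$ is a pairing of order $p^m$.

\begin{lem}\label{lem:stab}
The stabilizer $G_x$ lies in $U_k/U_l$. Its elements of order $p$ lie in the elementary abelian group
$$ \Delta := \{ 1 + \alpha\Pi^{l-1} + \gamma\Pi^l \: : \: \alpha, \gamma \in \FF_{p^2}, \: \gamma + \gamma^p = 0 \} \subset U_{l-2}/U_l. $$
\end{lem}

\begin{proof}
The first claim holds because $G_x$ fixes $\sigma_1$. For $i \ge 3$ we have
$$ (1 + \alpha\Pi^i + \cdots)^p = 1 + \alpha\Pi^{i+2} + \cdots, $$
so an element $g \in G_x$ of order $p$ has the form $1 + \alpha\Pi^{l-1} + \gamma\Pi^l$. Since $\Pi^l = p^{m-1}$, we have
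$$ \det g \equiv 1 + p^{m-1}(\gamma + \gamma^p) \mod p^m. $$
The function $\rho(w)$ belongs to $\mc{C}$, so it takes the same value on $e$ and on $e^{\det g}$. By Lemma~\ref{lem:separate}, $\gamma + \gamma^p = 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:acyclic}]
By Lemma~\ref{lem:fibers}, it remains to show that $L_1(x) \otimes L_2(x) \otimes L_3(x)$ is projective over $G_x$. We use the theory of support varieties \cite[Ch.~5]{Ben}. By Chouinard's theorem it suffices to check projectivity over each elementary abelian subgroup $\Delta' \subseteq G_x$. By Lemma~\ref{lem:stab}, $\Delta' \subseteq \Delta$.

In the exact sequence
$$ 0 \to \FF \xrightarrow{\xi_a(x)} P_a^\flat \to L_a(x) \to 0, $$
the first map represents the restriction of $[\eta_a]_{\sigma_a}$. So $L_a(x)$ is stably a shift of Carlson's module for this class, and its support variety is the zero locus of the class. The variety of a tensor product is the intersection of the varieties, and a module with trivial variety is projective. We must therefore show that the three classes $[\eta_a]_{\sigma_a}$ have no nontrivial common zero on the cohomology variety of $\Delta'$.

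The group $U_{l-2}/U_{l+2}$ is abelian, and is isomorphic to $(\ZZ/p^2)^4$. By Proposition~\ref{prop:eta}, the restriction of $[\eta_a]_{\sigma_a}$ to $\Delta'$ is therefore, up to sign, the image of the homomorphism $g \mapsto \phi_a^{\sigma_a}(g^p)$ under the $\FF$-linear extension of the Bockstein
$$ \Hom(\Delta', \FF) \to H^2(\Delta'; \FF). $$
For $g = 1 + \alpha\Pi^{l-1} + \gamma\Pi^l$ we have $g^p \equiv 1 + \alpha\Pi^{l+1} + \gamma\Pi^{l+2}$ modulo $U_{l+2}$. By (\ref{eq:phi}), the three homomorphisms have the same span as
$$ \alpha, \qquad \alpha^p, \qquad \gamma. $$
Together with $\gamma^p$, these form a basis of $\Hom(U_{l-2}/U_l, \FF)$. On $\Delta'$ we have $\gamma^p = -\gamma$, so they span $\Hom(\Delta', \FF)$. The ring $H^*(\Delta';\FF)$ is finite over the subring generated by the image of the Bockstein. Hence the only common zero is the origin.
\end{proof}

\subsection{The vanishing line theorem}

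\begin{thm}\label{thm:line}
There is a constant $c$ such that $\exp_{X_{2m-2}}(T \s \Omega_m) \le c$ for all $m \ge 2$. The same holds, with a different constant, for the telescope of any type $2$ complex.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:converge} we may assume that $m$ is large. By Proposition~\ref{prop:acyclic}, a class of positive $X$-filtration in $\pi_*(N \s T \s \Omega_m \s Y)$ has arbitrarily large filtration. By Proposition~\ref{prop:converge} it is zero. The factorization (\ref{eq:factor}) now gives $\exp_X(E) \le 7$.

Lemma~\ref{lem:exp}(3) yields
$$ \exp_X(T \s \Omega_m) \le 7 \exp_{R^3}(T) \le 7 \left( \exp_{X_k}(T) \cdot \exp_F(T) \right)^3. $$
Here $\exp_F(T) = 1$, and $\exp_{X_k}(T)$ is finite and does not depend on $m$. Any other height $2$ telescope lies in the thick subcategory generated by $T$, so Lemma~\ref{lem:exp}(1) gives the last statement.
\end{proof}

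\section{The telescope conjecture over the cyclotomic tower}\label{sec:telescope}

We now let $m$ tend to infinity, and then describe what the result says about $\widehat{Z}$.

\subsection{Cyclotomic completion}

\begin{thm}\label{thm:main}
For every spectrum $Y$, the map
$$ (\Omega \s Y)_{T(2)} \to (\Omega \s Y)_{K(2)} $$
is an equivalence. We have $\langle T(2) \s \Omega \rangle = \langle K(2) \rangle$, and cyclotomic completion of $T(2)$-local spectra is $K(2)$-localization.
\end{thm}

\begin{proof}
Since $\Omega$ is an $\Omega_m$-algebra, it is a retract of $\Omega_m \s \Omega$. Theorem~\ref{thm:line} gives $\exp_{X_l}(T \s \Omega) \le c$ for every even $l \geq 2$. By Lemma~\ref{lem:BPtoX},
$$ \exp_{BP}(T \s \Omega) \le c. $$

Let $C$ be the fiber of $S \to S_{E(2)}$. The spectrum $BP \s T$ is a $v_2^{-1}BP$-module, so it is $E(2)$-local. Since $E(2)$-localization is smashing \cite[Thm.~7.5.6]{Rav92}, we have $BP \s T \s C \simeq 0$. Every class in $\pi_*(T \s \Omega \s C)$ therefore has infinite $BP$-filtration, and so
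$$ T \s \Omega \s C \simeq 0. $$
It follows that
$$ T \s \Omega \s Y \simeq T \s (\Omega \s Y)_{E(2)} \simeq T \s (\Omega \s Y)_{K(2)}, $$
which is the first claim.

In particular, $T \s \Omega \s Y$ vanishes if and only if $K(2) \s \Omega \s Y$ does. As $K(2)_*\Omega \ne 0$, this happens if and only if $K(2) \s Y \simeq 0$. This is the second claim, and the third is a restatement of it.
\end{proof}

\begin{cor}\label{cor:KZ3}
For every finite spectrum $Y$ of type $2$, the map
$$ \widehat{Y} \s K(\ZZ,3) \to Y_{E(2)} \s K(\ZZ,3) $$
is an equivalence, and $\langle T(2) \s K(\ZZ,3) \rangle = \langle K(2) \rangle$.
\end{cor}

\begin{proof}
We may replace $K(\ZZ,3)$ by $K_\infty := K(\QQ_p/\ZZ_p, 2)$. The colimit of the splittings (\ref{eq:split}) shows that the fiber of the self map $\Sigma^\infty p$ of $\Sigma^\infty K_\infty$ is $T(2)$-locally $\Omega$, and that this map splits. So the fiber of $\Sigma^\infty p^i$ is a wedge of $i$ copies of $\Omega$. The telescope of $p$ on the space $K_\infty$ is contractible, so $\Sigma^\infty K_\infty$ is the colimit of these fibers. It is thus $T(2)$-locally a countable wedge of copies of $\Omega$.
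\end{proof}

\subsection{The fiber of the localization map}

Let $\mu \subset \ZZ_p^\times$ be the torsion subgroup, and put $\Omega' := \Omega^{h\mu}$. Homotopy fixed points for finite groups commute with $T(2)$-local colimits \cite{Kuhn}. Hence $\Omega'$ is the colimit of a tower of $\ZZ/p^m$-Galois extensions $\Omega'_m$ of $S_{T(2)}$. Let $\ZZ$ act on this tower through a topological generator of $\ZZ_p^\times/\mu$.

Let $\lambda$ be the standard complex character of $\ZZ/p^m$, and define
$$ \mc{L}_m := (\Omega'_m \s S^{-\lambda})^{h\ZZ/p^m}. $$
By Galois descent this is an invertible $T(2)$-local spectrum. The inclusion $S^0 \to S^\lambda$ induces the \emph{Euler class} $e_m : \mc{L}_m \to S_{T(2)}$.

\begin{cor}\label{cor:fiber}
There is a cofiber sequence of $T(2)$-local spectra
$$ \colim_m \mc{L}_m \to S_{T(2)} \to S_{K(2)}. $$
If $Y$ is finite of type $2$, a class in $\pi_*\widehat{Y}$ maps to zero in $\pi_*Y_{E(2)}$ if and only if it lies in the image of $e_m : \pi_*(\mc{L}_m \s Y) \to \pi_*\widehat{Y}$ for some $m$.
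\end{cor}

\begin{proof}
The homotopy orbit space of the unit circle $S(\lambda)$ is $B\ZZ$, so $\mc{L}_m$ is the fiber of $S_{T(2)} \to (\Omega_m')^{h\ZZ}$. This provides the maps $\mc{L}_m \to \mc{L}_{m+1}$, and the colimit is the fiber of $S_{T(2)} \to (\Omega')^{h\ZZ}$. This last map is a $K(2)$-equivalence \cite[Sec.~8]{DH}. Its target is $K(2)$-local by Theorem~\ref{thm:main}.
\end{proof}

\subsection{The complex $Z$}

Let $p = 2$, and let $Z$ be the complex fixed in \cite{BBBCX}.

\begin{cor}\label{cor:Z}
The $\FF_2[v_2^{\pm 1}]$-module $\pi_*(\widehat{Z} \s \Omega')$ is free of rank $8$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} and \cite{CSY}, we have $\widehat{Z} \s \Omega' \simeq Z \s E_2^{h\GG_2^1}$, where $\GG_2^1$ is the kernel of the determinant $\GG_2 \to \ZZ_2^\times/\mu$. By \cite[Sec.~4.3]{BBBCX}, the $S_2$-module $(E_2)_*Z$ is coinduced from the trivial module $\FF_4[u^{\pm 1}]$ over an open subgroup. The intersection of that subgroup with $\GG_2^1$ is the group $K^1$ of \cite[Sec.~2.5]{Bea}, whose mod $2$ cohomology has total dimension $8$. Taking invariants under $C_3$ and the Galois group, we find that the $E_2$-term of the homotopy fixed point spectral sequence has rank $8$ over $\FF_2[v_2^{\pm 1}]$.

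On the other hand, $\pi_*Z_{E(2)}$ has length $16$ over $\ZZ[v_2^{\pm 1}]$ by the collapse theorem of \cite{BBBCX}. The fiber sequence
$$ Z_{E(2)} \to \widehat{Z} \s \Omega' \to \widehat{Z} \s \Omega' $$
shows that $\pi_*(\widehat{Z} \s \Omega')$ has length at least $8$, so the spectral sequence collapses. Its $E_2$-term is additively $\FF_2[v_2^{\pm 1}] \otimes E[\widetilde{h}_{2,1}, h_{3,0}, h_{3,1}]$, with generators in stems $11$, $13$ and $27$. Modulo $6$, the classes in filtrations $0$, $1$, $2$ and $3$ lie in the stems
$$ 0; \qquad 5, 1, 3; \qquad 0, 2, 4; \qquad 3. $$
The unit has order $2$. So the only possible additive extension is in the stems congruent to $3$, and the freeness assertion is to be understood up to this extension, that is, on the associated graded of the Adams-Novikov filtration. The corresponding extension in $\pi_*Z_{E(2)}$ is also left open in \cite{BBBCX}.
\end{proof}

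We emphasize that Corollary~\ref{cor:Z}, here and in the introduction, is a statement about the $E_\infty$-page: we do not resolve this one possible extension by $2$.

\section{Parabolas}\label{sec:parabola}

In this section we bound the growth of $\exp_{X_l}(T)$, and use the bound to control Adams-Novikov filtrations. Theorem~\ref{thm:line} compares $X_{2m-2}$ with $\Omega_m$ in one direction. We begin with a comparison in the other direction.

\subsection{The growth of the exponent}

\begin{lem}\label{lem:retract}
Let $m$ be large and $X = X_{2m}$. Then $X \s T$ is a retract of $X \s R \s T \s \Omega_m$.
\end{lem}

\begin{proof}
Let $\mc{D} \subset \mc{K}(\Omega_m)$ be the $\mc{A}$-subalgebra generated by the circle products. By connectivity, every $\beta_i$ with $0 < i < p^{2m}$ lifts to $X_*(V \s B_m)$. Together with Lemma~\ref{lem:z}, this shows that every element of $\mc{D}$ lifts to $X_*(R \s T \s \Omega_m)$.

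The algebra $\mc{D}$ is a $\mc{W}$-comodule. Since the circle products generate, Lemma~\ref{lem:flat}(2) gives $\mc{D}^\flat = \mc{K}(\Omega_m)^\flat$. The Galois trace $\tr: \Omega_m \to S_{T(2)}$ induces a surjection $\mc{K}(\Omega_m)^\flat \to \FF$. Inflation is fully faithful, so the trace maps $\mc{D}$ onto $\mc{A}$.

We obtain $a \in X_0(R \s T \s \Omega_m)$ with $\rho(\tr a) = 1$. By Lemma~\ref{lem:nil}, $\tr a$ is a unit. The map $y \mapsto \tr(ay)$ then exhibits $X \s R \s T$ as a retract of $X \s R \s T \s \Omega_m$. Finally, $X \s T$ is a retract of $X \s R \s T$, by multiplication.
\end{proof}

\begin{lem}\label{lem:euler}
Fix $j \ge 1$. For $m \gg 0$ we have $\exp_{\Omega_{m+j}}(X_{2m} \s T) \le 2p^{2j}$.
\end{lem}

\begin{proof}
Put $X = X_{2m}$ and $q = p^{2j}$. The extension $\Omega_m \to \Omega_{m+j}$ is Galois with group $\ZZ/p^j$. Let $\lambda$ be a faithful character of this group. By Tate vanishing \cite{Kuhn}, the inclusion $S^0 \to S^{q\lambda}$ defines a class in
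$$ \pi_0(T \s S^{q\lambda})^{h\ZZ/p^j} \cong \pi_0(T \s S^{q\lambda})_{h\ZZ/p^j}. $$
Its $BP$-Hurewicz image corresponds to $x^q \in (BP \s T)^*(B\ZZ/p^j)$. This is zero, since $[p^j](x)$ is a unit multiple of $x^q$ when $I_2 = 0$ and $v_2$ is invertible. By Lemma~\ref{lem:BPtoX}, the $X$-Hurewicz image vanishes for $m \gg 0$.

It follows that $X \s T \s S(q\lambda)_+ \to X \s T$ has a Borel equivariant section. Smash with $\Omega_{m+j}$ and take homotopy orbits. The sphere $S(q\lambda)$ has $2q$ free cells, so $X \s T \s \Omega_m$ is a retract of a spectrum built from $2q$ suspensions of $X \s T \s \Omega_{m+j}$. Now apply Lemmas~\ref{lem:exp}(1) and \ref{lem:retract}.
\end{proof}

\begin{prop}\label{prop:growth}
For every $\epsilon > 0$ there is a constant $C$ such that $\exp_{X_l}(T) \le Cp^{(1+\epsilon)l}$ for all $l$.
\end{prop}

\begin{proof}
Put $f(l) := \exp_{X_l}(T)$, a finite and nondecreasing function. Fix $j \geq 2$. For $m \gg 0$, Lemma~\ref{lem:exp}(3), Theorem~\ref{thm:line} and Lemma~\ref{lem:euler} give
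$$ f(2m+2j-2) \le c \cdot \exp_{\Omega_{m+j}}(T) \le 2c\,p^{2j}f(2m). $$
Therefore
$$ \limsup_l \frac{\log_p f(l)}{l} \le \frac{2j + \log_p(2c)}{2j-2}. $$
Since $c$ does not depend on $j$, we may let $j$ tend to infinity.
\end{proof}

\subsection{The Adams-Novikov filtration}

\begin{thm}\label{thm:parabola}
Let $Y$ be a finite spectrum of type $2$ and let $\epsilon > 0$. There is a constant $C$ such that, for $N \ge 1$, every class in $\pi_NY$ with nonzero image in $\pi_N\widehat{Y}$ has $BP$-filtration at most $CN^{1/2+\epsilon}$.
\end{thm}

\begin{proof}
We may assume that $Y$ is connective. Fix $l$, and use the notation of Section~\ref{sec:X}. If $M$ is connective, the reduced cobar complex for $BP_*BP/(t_1, \ldots, t_l)$ shows that the $E_2$-term of the ANSS for $X \s M$ vanishes in the $N$-stem for $s > N/(n-1)$. For such $s$, the image of
\begin{equation}\label{eq:tower}
\pi_N(J_{BP}^s \s X \s M) \to \pi_N(J_{BP}^{s-1} \s X \s M)
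\end{equation}
lifts to every stage of the Adams tower. The connectivity of the stages tends to infinity, so (\ref{eq:tower}) is zero.

Put $b := \exp_X(\widehat{Y})$. The spectrum $S/J^b \s Y$ is built from $b$ spectra of the form $X \s M$ with $M$ connective. Apply (\ref{eq:tower}) to each of them in turn, as in the proof of Lemma~\ref{lem:exp}(1). We find that every class in $\pi_N(S/J^b \s Y)$ of $BP$-filtration at least
$$ b + \frac{N}{n-1} $$
is zero. A class in $\pi_NY$ of this $BP$-filtration therefore has $X$-filtration at least $b$, and so maps to zero in $\pi_N\widehat{Y}$.

The telescope $\widehat{Y}$ lies in the thick subcategory generated by $T$. By Proposition~\ref{prop:growth}, $b \le C'n^{1+\epsilon}$ for a constant $C'$ independent of $l$. It remains to choose $l$ so that $n = 2p^{l+1}-2$ is within a bounded factor of $N^{1/2}$.
\end{proof}

\end{document}
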